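\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\unm}{\tfrac12}
\newcommand{\Rr}{\mathring{R}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\Sym}{Sym}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title[On complete Einstein and warped product Einstein metrics]{On the existence of complete Einstein and warped product Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every open manifold of dimension $n\geq 4$ built from finitely or infinitely many handles of index at most $n-2$ admits a complete Einstein metric of negative scalar curvature. It is also the base of a non-trivial warped product Einstein metric with fibres of any given dimension. For finitely many handles the Einstein metric is conformally compact. In particular, for $n\geq 5$, every compact manifold whose boundary is connected and surjects on the fundamental group carries a conformally compact Einstein metric. The handles are attached by moving slowly through a family of warped product Einstein metrics joining hyperbolic space to a metric with a flat core.
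\end{abstract}

\maketitle

\section{Introduction}

If a warped product $g+w^2g_F$ with complete base $(M^n,g)$ and $m$-dimensional fibre is Einstein with constant $\lambda$, then the positive function $w$ solves
\[
 \Hess w=\frac wm\left(\Ric-\lambda g\right),
\]
and also $\Delta w=-\lambda w$ when $m=1$. A solution $(M,g,w)$ is known as a \emph{$(\lambda,n+m)$-Einstein manifold}, see \cite{HPW1}. It is \emph{non-trivial} if $w$ is not constant; the trivial solutions are Einstein manifolds. We consider only the case $\lambda<0$.

In the presence of enough symmetry, the topology of these spaces is understood. R.~Lafuente \cite{Laf}, building on work of C.~He, P.~Petersen and W.~Wylie \cite{HPW2}, showed that the homogeneous ones are one-dimensional extensions of algebraic solitons, and hence carry homogeneous Einstein metrics. By the solution of the Alekseevskii conjecture due to C.~B\"ohm and R.~Lafuente \cite{BL}, they are therefore diffeomorphic to $\RR^n$. More generally, an Einstein manifold with $\lambda<0$ and a cocompact connected group of isometries is the product of a homogeneous and a compact manifold \cite{MW}.

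Behind these results lies the basic question of the subject (cf.~\cite[Chapter 0]{Bss}): \emph{which manifolds admit a complete Einstein metric?} For open manifolds, the broadest answer we know of comes from complex geometry. The K\"ahler--Einstein metrics of S.-Y.~Cheng and S.-T.~Yau \cite{CY}, combined with Y.~Eliashberg's construction of Stein domains \cite{Eli}, cover the interiors of compact almost complex manifolds of dimension $n\geq 6$ with handles of index at most $n/2$. In the real setting, R.~Mazzeo and F.~Pacard \cite{MP} constructed boundary connected sums of conformally compact Einstein manifolds, which corresponds to handles of index one. We show that handles of every index up to $n-2$ can be attached, in any number and with no further condition.

\begin{theorem}\label{main}
Let $M^n$ be a connected manifold with a proper Morse function $M\to[0,\infty)$ all of whose critical points have index at most $n-2$.
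\begin{itemize}
\item[(i)] If $n\geq4$, then $M$ admits a complete metric with $\Ric=-(n-1)g$, whose curvature is bounded by a constant depending only on $n$.
\item[(ii)] For each integer $m\geq 1$ with $n+m\geq4$, there is a complete Einstein metric $g+w^2g_{S^m}$ on $M\times S^m$ with $\lambda<0$. Thus $M$ is a non-trivial $(\lambda,n+m)$-Einstein manifold.
\end{itemize}
\end{theorem}

The manifold need not be orientable or of finite topological type. For finitely many handles we also control the metric at infinity (see Section \ref{cc} for the definitions).

\begin{theorem}\label{maincc}
Let $X^n$, $n\geq4$, be a compact manifold with boundary having a handle decomposition with handles of index at most $n-2$. Then $X$ admits a conformally compact Einstein metric with smooth conformal infinity. If all the indices are at most $n-3$, then the conformal infinity can be chosen to contain a metric of positive scalar curvature.
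\end{theorem}

\begin{corollary}\label{coromain}
\begin{itemize}
\item[(i)] A compact connected manifold $X^n$, $n\geq5$, with non-empty connected boundary and $\pi_1(\partial X)\to\pi_1(X)$ surjective admits a conformally compact Einstein metric. In particular, every closed simply connected manifold of dimension at least $5$ admits a complete Einstein metric after one point is removed.
\item[(ii)] Every closed connected manifold of dimension at least $3$ which bounds a compact orientable manifold is the boundary of a conformally compact Einstein manifold. This includes all closed connected orientable $3$-manifolds.
\item[(iii)] The total space of any vector bundle of rank at least $2$ admits a complete Einstein metric, provided its dimension is at least $4$.
\item[(iv)] For every closed manifold $N$ of dimension at least $2$, there is an $\Or(2)$-invariant conformally compact Einstein metric on $N\times D^2$. That is, $N$ is the horizon of a static vacuum black hole with negative cosmological constant.
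\end{itemize}
\end{corollary}

By E.~Witten and S.-T.~Yau \cite{WY}, the topological hypothesis in (i) is necessary whenever the conformal infinity has positive scalar curvature. Our method does not treat handles of index $n-1$, and we do not know whether every open manifold of dimension $n\geq4$ has a complete Einstein metric. In dimension three, $S^2\times\RR$ has none.

The proof uses Einstein metrics $dr^2+a(r)^2g_{S^\ell}+b(r)^2g_\kappa$, where the \emph{core} $g_\kappa$ has constant curvature $-\kappa\in[-1,0]$. For $\kappa=1$ this is hyperbolic space, which is how any asymptotically hyperbolic manifold looks near an attaching sphere in its boundary. We let $\kappa$ decrease slowly along the core. Once $\kappa=0$, the core can be closed off by a large, almost flat disc, and this attaches the handle. The result is only approximately Einstein. The key fact, Lemma \ref{model}, is that $b^{2-n}$ is a barrier for the linearized Einstein operator on every one of the models. It gives estimates that do not depend on the number or the size of the handles.

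Several ingredients have a history. Doubly warped Einstein metrics of this kind are known, see \cite{Bhm}. For $\ell=1$ they are the Riemannian Kottler metrics, which appear in the gluing constructions of M.~Anderson \cite{And}, R.~Bamler \cite{Bam}, and J.~Fine and B.~Premoselli \cite{FP}; static perturbations of them are studied in \cite{ACD}. Slowly varying black branes are treated formally in the physics literature \cite{BHMR}. On the conformal boundary, our interpolation resembles the one used by B.~Ammann, M.~Dahl and E.~Humbert \cite{ADH} for the Yamabe invariant. The weighted maximum principle for the Einstein operator goes back to C.~R.~Graham and J.~Lee \cite{GL}.

Section \ref{pre} contains background on the gauged Einstein equation, conformally compact metrics and the models. The results above are proved in Section \ref{proof}.

\section{Preliminaries}\label{pre}

Throughout, $n\geq4$ unless otherwise stated, $\Delta=\tr\nabla^2$, and
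\[
 E=E(g)=\Ric_g+(n-1)g .
\]
We fix a smooth function $\chi:\RR\to[0,1]$ equal to $1$ near $(-\infty,0]$ and to $0$ near $[1,\infty)$.

\subsection{The Einstein equation in Bianchi gauge}

Let $\Rr$ denote the action of the curvature on symmetric $2$-tensors, with the sign for which $\Rr g=\Ric$, and let $\rho$ be its largest eigenvalue at each point. The trace of $\Rr$ is $-\unm\scal$, so $\rho>0$ wherever $\scal<0$. Put $\mathcal B_gh=-\divg_g h+\unm d\tr_g h$ and
\[
 \Phi(h)=E(g+h)+\Sym\nabla^{g+h}(\mathcal B_gh).
\]
By \cite[Theorem 1.174]{Bss},
\begin{equation}\label{expand}
 \Phi(h)=E+\unm Ph+\mathcal Q(h),\qquad Ph=\nabla^*\nabla h-2\Rr h+E\circ h+h\circ E .
\end{equation}
Here $P=\Delta_L+2(n-1)$, with $\Delta_L$ the Lichnerowicz Laplacian. The remainder $\mathcal Q(h)$ is a universal expression, at least quadratic in $(h,\nabla h,\nabla^2h)$, with coefficients involving $(g+h)^{-1}$ and $\Rm$. The next lemma is standard (cf.~\cite{Biq}).

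\begin{lemma}\label{gauge}
Suppose that $g'=g+h$ is smooth and complete, has bounded curvature, and satisfies $\Ric_{g'}\leq-g'$. If $\Phi(h)=0$ and $\omega=\mathcal B_gh$ is bounded with respect to $g'$, then $E(g')=0$.
\end{lemma}

\begin{proof}
Applying $2\mathcal B_{g'}$ to $\Phi(h)=0$ gives $\nabla^*\nabla\omega-\Ric(\omega)=0$ for the metric $g'$. Hence $\Delta|\omega|^2\geq2|\omega|^2$, and $\omega=0$ by the Omori--Yau maximum principle.
\end{proof}

\subsection{Conformally compact metrics}\label{cc}

Let $X$ be a compact manifold with boundary and let $x$ be a boundary defining function. A metric $g$ on the interior is \emph{conformally compact} if $\bar g=x^2g$ extends to a $C^2$ metric on $X$. The conformal class induced on $\partial X$ is its \emph{conformal infinity}. We call $g$ \emph{asymptotically hyperbolic} if $\bar g$ is smooth on $X$ and $|dx|_{\bar g}=1$ on $\partial X$. In that case each metric $\gamma_0$ in the conformal infinity determines a defining function and a collar in which
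\begin{equation}\label{normal}
 g=x^{-2}\bar g,\qquad \bar g=dx^2+\gamma_x,
\end{equation}
for a smooth family of metrics $\gamma_x$ on $\partial X$, see \cite[\S5]{GL}. For any metric of the form \eqref{normal}, the conformal change formula reads
\begin{equation}\label{conf}
 E(g)=\Ric_{\bar g}+x^{-1}\left((n-2)\Hess_{\bar g}x+(\Delta_{\bar g}x)\,\bar g\right).
\end{equation}
Thus $|E|+|\nabla E|=O(x)$, with norms taken in $g$. Moreover, if $\gamma_x$ is changed by a small amount $\eta$ in $C^3$ on a fixed coordinate domain, then $|E|+|\nabla E|$ changes by $O(\eta x)$.

The following result is needed only for regularity at the boundary. We write $C^{j,1/2}_\mu=x^\mu C^{j,1/2}$, where the H\"older norms of tensors are those defined by $g$.

\begin{theorem}\cite[Theorem C and Proposition D]{Lee}\label{lee}
On an asymptotically hyperbolic $n$-manifold, $P$ has no indicial roots in $(0,n-1)$. For each $\mu$ in that interval, $P:C^{2,1/2}_\mu\to C^{0,1/2}_\mu$ is Fredholm of index zero, and its kernel is the $L^2$ kernel.
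\end{theorem}

\subsection{A family of warped product Einstein metrics}

Let $k,\ell\geq1$ and $n=k+\ell+1$. For $\kappa\in[0,1]$ let $(\HH^k_\kappa,g_\kappa)$ be the simply connected space form of curvature $-\kappa$ (a line if $k=1$). On $\RR^{\ell+1}\times\HH^k_\kappa$ consider
\begin{equation}\label{models}
 G_\kappa=dr^2+a(r)^2g_{S^\ell}+b(r)^2g_\kappa .
\end{equation}
Write $\alpha=a'/a$, $\beta=b'/b$, $\sigma=\kappa/b^2$, $v=a^\ell b^k$ and $H=v'/v=\ell\alpha+k\beta$. In an adapted orthonormal frame the curvature operator is diagonal, with sectional curvatures
\begin{equation}\label{sec}
\begin{gathered}
 K_{ra}=-a''/a,\qquad K_{rb}=-b''/b,\qquad K_{ab}=-\alpha\beta,\\
 K_{aa}=a^{-2}-\alpha^2,\qquad K_{bb}=-\sigma-\beta^2 .
\end{gathered}
\end{equation}
The components of $E(G_\kappa)=0$ tangent to the level sets of $r$ are
\begin{equation}\label{ode}
 \alpha'+H\alpha=n-1+(\ell-1)a^{-2},\qquad \beta'+H\beta=n-1-(k-1)\sigma .
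\end{equation}
We include the existence proof because we need smooth dependence on $\kappa$.

\begin{lemma}\label{exist}
There are functions $a=a_\kappa$, $b=b_\kappa$ on $[0,\infty)$, with $b(0)=1$, for which \eqref{models} is a complete smooth metric with $E=0$, depending smoothly on $\kappa\in[0,1]$. They satisfy $\alpha>\beta>0$ for $r>0$. If $(k-1)(1-\kappa)=0$, then $a=\sinh r$ and $b=\cosh r$.
\end{lemma}

\begin{proof}
Put $a=re^{u_1}$, $b=e^{u_2}$ and $u=(u_1,ru_1',u_2,ru_2')$. Then \eqref{ode} becomes a system $ru'=F(r^2,\kappa,u)$, with $F$ analytic and $F(0,\kappa,0)=0$. The matrix $D_uF(0,\kappa,0)$ does not depend on $\kappa$ and has eigenvalues $-1$, $2-2\ell$, $0$, $1-\ell$. None of these is a positive integer, so the classical theorem of Briot and Bouquet gives a unique solution vanishing at $r=0$ and analytic in $(r,\kappa)$ for small $r$. By uniqueness it is even in $r$, so the metric is smooth at $r=0$. Uniqueness also gives the last assertion.

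Let
\[
 \mathcal C=H^2-\ell\alpha^2-k\beta^2-\ell(\ell-1)a^{-2}+k(k-1)\sigma-(n-1)(n-2).
\]
From \eqref{ode} one gets $(v^2\mathcal C)'=0$. Since $\mathcal C$ is bounded near $r=0$, it vanishes. Together with \eqref{ode} this is the remaining Einstein equation $H'+\ell\alpha^2+k\beta^2=n-1$, which implies $H\leq(n-1)\coth r$. Finally,
\[
 (v\beta)'=v\left(n-1-(k-1)\sigma\right),\qquad \left(v(\alpha-\beta)\right)'=v\left((\ell-1)a^{-2}+(k-1)\sigma\right).
\]
The first derivative is positive as long as $b\geq1$, so $\beta>0$ throughout. The second is non-negative, so $\alpha>\beta$. Hence $\alpha$ and $\beta$ are bounded away from $r=0$, and the solution exists for all $r$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{maincc}}\label{proof}

We first find a barrier on the models. We then show that an approximately Einstein metric with an approximate barrier is close to an Einstein metric, and finally that such approximate data can be extended over a handle.

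\begin{lemma}\label{model}
The metrics $G_\kappa$ have the following properties, uniformly in $\kappa\in[0,1]$.
\begin{itemize}
\item[(i)] $\beta\leq1$ and $\cosh r\leq b\leq e^r$. For $r\geq1$ the functions $\log(a/\sinh r)$ and $\log(b/\cosh r)$ are bounded, and each of their derivatives in $r$ is $O(e^{-2r})$.
\item[(ii)] $K_{rb}\leq-1$ and $K_{ab}\leq-1$.
\item[(iii)] $(\Delta+2\rho)\,b^{2-n}\leq0$.
\item[(iv)] For each $\ve\in(0,1)$ there are $\delta\in(0,1)$ and $C_0>0$, depending only on $n$ and $\ve$, such that $\psi(b)=b^{-\delta}+C_0b^{2-n}$ satisfies
\[
 (\Delta+2\rho)\,\psi(b)\leq\tfrac\ve2\,\psi(b),\qquad |\nabla\psi(b)|\leq(n-2)\,\psi(b).
\]
\end{itemize}
\end{lemma}

\begin{proof}
We measure the deviation from constant curvature by
\[
 p=1-\sigma-\beta^2,\qquad q=\alpha\beta-1,\qquad z=b''/b-1 .
\]
Thus $K_{bb}=-1+p$, $K_{ab}=-1-q$ and $K_{rb}=-1-z$. The Einstein equations say that
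\begin{equation}\label{rel}
\begin{gathered}
 (k-1)p=z+\ell q,\qquad K_{ra}=-1+\tfrac k\ell z,\\
 (\ell-1)(K_{aa}+1)=k\left(q-\tfrac z\ell\right).
\end{gathered}
\end{equation}
In particular $\alpha'=1-\alpha^2-\frac k\ell z$ and $\beta'=1-\beta^2+z$. Differentiating $p$ and $q$ gives
\begin{equation}\label{pq}
 p'=-2\beta(p+z),\qquad q'=-(\alpha+\beta)q+\left(\alpha-\tfrac k\ell\beta\right)z ,
\end{equation}
and with the first identity in \eqref{rel} we obtain
\begin{equation}\label{coop}
\begin{aligned}
 \left(b^{n-1}z\right)'&=\ell(\alpha-\beta)\,b^{n-1}(q-z),\\
 \left(a^{\ell+1}b^{1-\ell}(q-z)\right)'&=\tfrac{(\ell-1)(n-1)}{\ell}\,\beta\,a^{\ell+1}b^{1-\ell}\,z .
\end{aligned}
\end{equation}
At $r=0$ we have $q=z=(k-1)(1-\kappa)/(\ell+1)$. If this number is zero, then $q\equiv z\equiv0$ and $p=(1-\kappa)b^{-2}$. If it is positive, the second equation in \eqref{coop} gives $q\geq z$ as long as $z>0$, and then the first shows that $z$ never vanishes. So in all cases $0\leq z\leq q$ and $p\geq0$, which proves (ii).

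By \eqref{pq}, $b^2p$ is non-increasing, so $p\leq(1-\kappa)b^{-2}$ and
\begin{equation}\label{decay}
 0\leq1-\beta^2=p+\sigma\leq b^{-2}.
\end{equation}
This yields $\beta\leq 1$ and $\cosh r\leq b\leq e^r$. It follows that $q$, $z$, $\beta-1$ and $\alpha-1=(1+q)/\beta-1$ are $O(e^{-2r})$ for $r\geq1$. These four functions solve an autonomous polynomial system with a zero at the origin, so their derivatives obey the same bound. This proves (i).

By \eqref{rel}, all the curvatures $K_{ij}$ of coordinate planes in an adapted frame are at least $-(1+q)$. Since $\sum_{j\neq i}K_{ij}=-(n-1)$, every symmetric $h$ satisfies (cf.~\cite[12.71]{Bss})
\begin{align*}
 \langle\Rr h,h\rangle&=\sum_{i\neq j}K_{ij}\left(h_{ii}h_{jj}-h_{ij}^2\right)\\
 &=-(n-1)\sum_ih_{ii}^2-\sum_{i<j}K_{ij}(h_{ii}-h_{jj})^2-\sum_{i\neq j}K_{ij}h_{ij}^2\\
 &\leq(1+nq)\,|h|^2 .
\end{align*}
If $\ell=1$, then $q=z$ by \eqref{coop}. Hence $2q\leq z+\ell q=(k-1)p\leq(n-3)p$ for every $\ell\geq1$. Using $\beta^2+\sigma+p=1$ we get
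\begin{equation}\label{rho}
 2\rho\leq2+n(n-3)p=2\beta^2+2\sigma+(n-1)(n-2)p .
\end{equation}
On the other hand, $\Delta\log b=n-1-(k-1)\sigma$ by \eqref{ode}, so for any $\nu$
\begin{equation}\label{lap}
 -b^\nu\Delta b^{-\nu}=\nu\left((n-1-\nu)\beta^2+(\ell+1)\sigma+(n-1)p\right).
\end{equation}
For $\nu=n-2\geq2$, comparing \eqref{lap} with \eqref{rho} term by term gives (iii).

For (iv), choose $\delta\in(0,1)$ with $\delta(n-1-\delta)\geq2-\ve/4$, which is possible since $n\geq4$. By \eqref{decay}, \eqref{rho} and \eqref{lap},
\[
 (\Delta+2\rho)\,b^{-\delta}\leq\left(\tfrac\ve4+n^2b^{-2}\right)b^{-\delta}.
\]
For $C_0$ large we have $n^2b^{-2-\delta}\leq\frac\ve4\psi(b)$ for all $b\geq1$, and (iii) gives the first inequality. The second follows from $\beta\leq1$.
\end{proof}

We also allow $k=0$, in which case the model is hyperbolic space, $r$ is the distance to a point and $b=\cosh r$. Then \eqref{decay}, \eqref{rho} and \eqref{lap} hold with $\sigma=b^{-2}$ and $p=0$, and hence so does (iv).

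A metric $g$ and a smooth function $0<\vp\leq1$ form a \emph{$(\Lambda,\ve)$-pair} if at every point
\begin{itemize}
\item[(a)] $|\nabla^j\Rm|\leq\Lambda$ for $0\leq j\leq3$, and $|\nabla\vp|\leq\Lambda\vp$;
\item[(b)] $|h|^2\leq\Lambda\sum_{i,j}|R(e_i,e_j)\cdot h|^2$ for all traceless symmetric $h$, where $\{e_i\}$ is an orthonormal basis;
\item[(c)] $(\Delta+2\rho)\vp\leq\ve\vp$;
\item[(d)] $|E|+|\nabla E|\leq\ve\vp$.
\end{itemize}
Condition (c) allows $\vp$ to fall slightly short of being a barrier. This loss is recovered from (b), which rules out equality in Kato's inequality.

\begin{lemma}\label{perturb}
Given $n$ and $\Lambda$ there are $\ve\in(0,1)$ and $C>0$ with the following property. If $(g,\vp)$ is a $(\Lambda,\ve)$-pair and $g$ is complete, then there is a smooth symmetric tensor $h$ with $\Phi(h)=0$ and
\[
 E(g+h)=0,\qquad |h|+|\nabla h|+|\nabla^2h|\leq C\ve\vp\leq\unm .
\]
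It is invariant under all isometries of $g$ that preserve $\vp$.
\end{lemma}

\begin{proof}
Let $\mathcal X^j$, $j=0,2$, be the Banach space of symmetric $2$-tensors with finite norm
\[
 \|h\|_j=\sup\,\vp^{-1}\Big(\sum_{i\leq j}|\nabla^ih|+[\nabla^jh]_{1/2}\Big).
\]
The H\"older seminorm at a point is defined by parallel transport along the geodesics of length at most one that start there. By (a), the pull-back of $g$ under any exponential map is uniformly bounded in $C^3$ and uniformly positive on a ball of fixed radius, on which $\vp$ varies by a bounded factor. All local estimates are made on these balls, so no bound on the injectivity radius is needed.

We claim that for small $\ve$ there is $C_1=C_1(n,\Lambda)$ such that
\begin{equation}\label{apriori}
 \|h\|_2\leq C_1\|(P+\tau)h\|_0\qquad\hbox{for all }h\in\mathcal X^2,\ \tau\in[0,1].
\end{equation}
By the Schauder estimates it suffices to bound $\sup|h|/\vp$. If this fails, there are complete $(\Lambda,\ve_i)$-pairs $(g_i,\vp_i)$ with $\ve_i\to0$, numbers $\tau_i\in[0,1]$ and tensors $h_i$ such that $\sup|h_i|/\vp_i=1$ and $\|(P+\tau_i)h_i\|_0\to0$. Choose points $o_i$ at which $|h_i|/\vp_i\to1$. Divide $h_i$ and $\vp_i$ by $\vp_i(o_i)$, and pull everything back by $\exp_{o_i}$.

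Along a subsequence, on a small ball, $g_i\to g$ and $h_i\to h$ in $C^2$, $\tau_i\to\tau$, and $\vp_i$ converges uniformly to a positive Lipschitz function $\vp$. The limit satisfies (b), $E(g)=0$ and $(P+\tau)h=0$, and $-\Delta\vp\geq2\rho\vp$ holds weakly. Also $|h|\leq\vp$, with equality at the origin. Near the origin write $h=ue$ with $u=|h|>0$. Then
\[
 0=\langle(P+\tau)h,e\rangle=-\Delta u+\left(|\nabla e|^2+\tau-2\langle\Rr e,e\rangle\right)u,
\]
and therefore, weakly,
\begin{equation}\label{smp}
 -\Delta(\vp-u)\geq2\rho(\vp-u)+\left(|\nabla e|^2+\tau+2\rho-2\langle\Rr e,e\rangle\right)u\geq0 .
\end{equation}
The strong maximum principle \cite[Theorem 8.19]{GT} gives $\vp=u$ near the origin. Then \eqref{smp} forces $\nabla e=0$ and $\langle\Rr e,e\rangle=\rho$. A parallel tensor is annihilated by the curvature, so $e$ is a multiple of $g$ by (b). But then $\rho=-(n-1)$, whereas $\rho>0$. This proves \eqref{apriori}.

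Next, $P+1:\mathcal X^2\to\mathcal X^0$ is onto. Indeed, suppose that $(P+1)h=f$ on a smooth compact domain and that $h=0$ on its boundary. Where $h\neq0$ we have
\[
 -\Delta|h|\leq(2\rho+2\ve-1)|h|+|f| .
\]
Evaluating at a maximum of $|h|/\vp$ and using (c) gives $(1-3\ve)|h|\leq\|f\|_0\,\vp$. So the Dirichlet problem is uniquely solvable, and by exhaustion and the Schauder estimates we obtain a global solution in $\mathcal X^2$. The method of continuity and \eqref{apriori} now show that $P:\mathcal X^2\to\mathcal X^0$ is an isomorphism with $\|P^{-1}\|\leq C_1$.

By (d), $\|E\|_0\leq C_2\ve$. Since $\vp\leq1$, small tensors satisfy
\[
 \|\mathcal Q(h)-\mathcal Q(h')\|_0\leq C_2\left(\|h\|_2+\|h'\|_2\right)\|h-h'\|_2 ,
\]
with $C_2=C_2(n,\Lambda)$. After decreasing $\ve$, the map $h\mapsto-2P^{-1}(E+\mathcal Q(h))$ is a contraction of the ball of radius $4C_1C_2\ve$ in $\mathcal X^2$. Its fixed point solves $\Phi(h)=0$ by \eqref{expand}. It is smooth by elliptic regularity and invariant by uniqueness. Finally $\Ric_{g+h}=-(n-1)g+O(\ve)$, so Lemma \ref{gauge} applies.
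\end{proof}

We now fix the constants. By Lemma \ref{model}, (i), the curvature of the models and each of its derivatives are uniformly bounded. The models also satisfy (b) with a uniform constant. Indeed, if $e_i$ is tangent to $\RR^{\ell+1}$ and $e_j$ to the core, then by Lemma \ref{model}, (ii), $R(e_i,e_j)$ is the rotation $e_i\wedge e_j$ times a factor of absolute value at least one, and these rotations generate $\mathfrak{so}(n)$. Choose $\Lambda\geq2n$ so that the curvature conditions in (a) and (b) hold with $\Lambda/2$ on all $n$-dimensional models. Let $\ve$ be given by Lemma \ref{perturb}, and then let $\delta$ and $\psi$ be given by Lemma \ref{model}, (iv). All of these depend only on $n$. We say that (a)--(d) hold \emph{strictly} on a set if they hold there with some constants $\Lambda'<\Lambda$ and $\ve'<\ve$.

It is convenient to simplify the models near infinity. For $R\geq1$ put $A_\kappa=a_\kappa(R)/\sinh R$ and $B_\kappa=b_\kappa(R)/\cosh R$, and define
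\[
 \tilde a_\kappa=a_\kappa^{\chi(r-R)}(A_\kappa\sinh r)^{1-\chi(r-R)},\qquad
 \tilde b_\kappa=b_\kappa^{\chi(r-R)}(B_\kappa\cosh r)^{1-\chi(r-R)} .
\]
Note that $\tilde a_1=\sinh r$ and $\tilde b_1=\cosh r$. Given a Riemannian manifold $(N^k,g_N)$ and a smooth \emph{function} $\kappa:N\to[0,1]$, consider on $\RR^{\ell+1}\times N$ the smooth metric and function
\begin{equation}\label{adiab}
 G=dr^2+\tilde a_\kappa(r)^2g_{S^\ell}+\tilde b_\kappa(r)^2g_N,\qquad \Psi=\psi(\tilde b_\kappa(r)).
\end{equation}
Let $\Rm_1$ be the algebraic curvature tensor of constant curvature one for $g_N$. A family of triples $(N,g_N,\kappa)$ depending on a parameter $T$ is called \emph{slow} if $d\kappa$, $\Rm_{g_N}+\kappa\Rm_1$ and each of their covariant derivatives tend uniformly to zero as $T\to\infty$.

\begin{lemma}\label{slow}
Let $c>0$ and let a slow family be given. If $R$ is large enough, and then $T$ is large enough, the pair $(G,c\Psi)$ satisfies {\rm(a)--(d)} strictly over the points of $N$ at distance at least one from $\partial N$.
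\end{lemma}

\begin{proof}
First take $N=\HH^k_\kappa$ with $\kappa$ constant, and call the resulting metric $\tilde G_\kappa$. By Lemma \ref{model}, (i), the functions $\log(\tilde a/a)$ and $\log(\tilde b/b)$ are $O(e^{-2R})$, as is each of their derivatives. So for $R$ large (a)--(c) hold with the constants $2\Lambda/3$ and $2\ve/3$. The tensor $E(\tilde G_\kappa)$ vanishes for $r\leq R$. For $r\geq R$, \eqref{sec} shows that it is $O(e^{-2r})$ together with its derivative. Hence
\[
 |E(\tilde G_\kappa)|+|\nabla E(\tilde G_\kappa)|\leq Ce^{-R}e^{-r},\qquad \Psi\geq C^{-1}e^{-r},
\]
with $C$ independent of $R$ and $\kappa$; the second inequality uses $\delta<1$. For $R$ large, (d) therefore holds for $c\Psi$ with the constant $2\ve/3$.

Fix such an $R$, and let $o\in N$. In exponential coordinates on the unit ball at $o$, the data $(g_N,\kappa)$ differ from $(g_{\kappa(o)},\kappa(o))$ by $o(1)$ in every $C^j$ norm as $T\to\infty$, uniformly in $o$. On $\{r\leq R+1\}$ it follows that $(G,\log\Psi)$ is $o(1)$-close in every $C^j$ norm to the corresponding data of $\tilde G_{\kappa(o)}$. On $\{r\geq R+1\}$ put $x=e^{-r}$. Then $x\tilde b_\kappa=\unm B_\kappa(1+x^2)$ and
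\begin{equation}\label{Gbar}
 x^2G=dx^2+\tfrac14A_\kappa^2(1-x^2)^2g_{S^\ell}+\tfrac14B_\kappa^2(1+x^2)^2g_N .
\end{equation}
These differ from the expressions for $\tilde G_{\kappa(o)}$ by $o(1)$ in every $C^j$ norm, up to $x=0$. So the same closeness holds uniformly in this region, and by \eqref{conf} the quantity $|E|+|\nabla E|$ changes by $o(1)e^{-r}$. The lemma follows.
\end{proof}

Let $X$ be a compact $n$-manifold with boundary, possibly disconnected or empty. A pair $(g,\vp)$ on its interior is called \emph{good} if $g$ is asymptotically hyperbolic, (a)--(d) hold strictly, $\sup\vp<1$, and $\vp/x^\delta$ is bounded above and below by positive constants. The next lemma is the main step. Ordinary handles correspond to $N=D^k$.

\begin{lemma}\label{handle}
Let $N^k$ be a compact manifold with possibly empty boundary $Z$, where $0\leq k\leq n-2$, and let $\ell=n-k-1$. Let $X'$ be obtained from $X$ by attaching $N\times D^{\ell+1}$ along an embedding $Z\times D^{\ell+1}\to\partial X$. If $X$ has a good pair $(g,\vp)$, then $X'$ has a good pair which agrees with $(g,\vp)$ on any prescribed compact subset of the interior of $X$.
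\end{lemma}

\begin{proof}
If $k=0$, add hyperbolic space with the function $c\psi(\cosh r)$, for a small $c>0$. If $k\geq1$ and $Z=\emptyset$, fix a metric $\gamma_N$ on $N$ and apply Lemma \ref{slow}, with $c$ small, to the slow family $(N,T^2\gamma_N,0)$. Assume from now on that $Z\neq\emptyset$.

\smallskip\noindent\emph{Coordinates near $Z$.}
Write $g$ in the form \eqref{normal}, and let $y\in\RR^{\ell+1}$ be the coordinate on the second factor of $Z\times D^{\ell+1}$. After an isotopy of the embedding we may assume that $\gamma_0=\gamma_Z+|dy|^2$ at the points of $Z\times\{0\}$, where $\gamma_Z$ is the induced metric. Define $s\in\RR$ and polar coordinates $(r,\theta)$ on $\RR^{\ell+1}$ by
\[
 x=\frac{e^{-s}}{\cosh r},\qquad y=e^{-s}\tanh r\;\theta .
\]
For large $S$ the set $\{s>S\}=\{x^2+|y|^2<e^{-2S}\}$ is a bundle of half balls over $Z$. On it,
\[
 g_0:=\frac{dx^2+|dy|^2+\gamma_Z}{x^2}=dr^2+\sinh^2r\,g_{S^\ell}+\cosh^2r\left(ds^2+e^{2s}\gamma_Z\right).
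\]
The tensor $x^2(g-g_0)$ is smooth and vanishes along $Z$, so $g-g_0$ and each of its covariant derivatives are $O(e^{-s})$. The curvature of $g_0$ tends uniformly to $-1$ as $s\to\infty$, and $\Delta_{g_0}$ acts on functions of $r$ as in the hyperbolic model. We can therefore fix $S$ so large that $(g,\psi(\cosh r))$ satisfies (a)--(c) strictly on $\{s\geq S\}$, and that this set misses the prescribed compact set. Note that $\nabla s$ and $\nabla^2s$ are bounded there.

\smallskip\noindent\emph{The core.}
For $T>S+2$ define $\xi:[T,3T]\to\RR$ by $\xi(T)=T$ and $\xi'(s)=\chi(s/T-2)$. Thus $\xi(s)=s$ for $s\leq2T$, and $\xi$ is constant near $3T$. On $Z\times[T,3T]$ put
\[
 g_N=ds^2+e^{2\xi(s)}\gamma_Z,\qquad \kappa=\xi'(s)^2 .
\]
Fix a metric $\gamma_N$ on $N$ which is a product near the boundary and induces $\gamma_Z$ on it. Attach $(N,e^{2\xi(3T)}\gamma_N)$ along $Z\times\{3T\}$, and extend $\kappa$ by zero. This gives a manifold $N_T$ diffeomorphic to $N$. The sectional curvatures of the collar are $-\xi''-\xi'^2$ and $e^{-2\xi}K_Z-\xi'^2$. Since $\xi\geq T$ and all derivatives of $\xi'$ are $O(1/T)$, the family $(N_T,g_N,\kappa)$ is slow.

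\smallskip\noindent\emph{The new pair.}
Remove the half balls $\{s>T\}$ from $X$. The new face is the product of $Z$ with a closed hemisphere, which is the compactification $D^{\ell+1}$ of $\RR^{\ell+1}$ with boundary coordinate $1/\cosh r$. Gluing $N_T\times D^{\ell+1}$ to this face produces $X'$. We count the cap $N$ as part of $\{s\geq3T\}$.

The metric $G$ in \eqref{adiab} equals $g_0$ for $T\leq s\leq2T$, where also $\Psi=\psi(\cosh r)$. Extend $\Psi$ to $S\leq s\leq T$ by this formula, and set
\begin{align*}
 g'&=\chi(s-T)\,g+\left(1-\chi(s-T)\right)G,\\
 \vp'&=\chi(s-T+1)\,\vp+c\left(1-\chi(s-S)\right)\Psi
\end{align*}
on $\{s\geq S\}$, with $(g',\vp')=(g,\vp)$ elsewhere. For $s\leq2T$ the metric $g'$ has the form \eqref{normal}. Together with \eqref{Gbar}, this shows that $g'$ is asymptotically hyperbolic on $X'$. Since $\Psi$ is comparable to $e^{-\delta r}$, the function $\vp'$ is comparable to the $\delta$-th power of a defining function. We now choose $c$, $R$ and $T$, in this order, and check (a)--(d) region by region.

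On $\{S\leq s\leq S+1\}$ we have $g'=g$, and $\vp'-\vp$ and its first two derivatives are bounded by $Cc\,\vp$. Fix $c$ so small that (a)--(d) still hold strictly there and that $\sup\vp+c\,\psi(1)<1$. Then $\sup\vp'<1$.

On $\{S+1\leq s\leq T-1\}$ we have $g'=g$ and $\vp'=\vp+c\Psi$. The inequalities (a) and (c) hold for both summands, hence for the sum. Condition (b) is unchanged, and (d) holds because $\vp'\geq\vp$.

On $\{T-1\leq s\leq T\}$ again $g'=g$, and $\vp\leq Cx^\delta\leq Ce^{-\delta T}\Psi$ with $C$ independent of $T$. The function $f=\chi(s-T+1)\vp$ satisfies $|\nabla f|\leq C\vp$ and $(\Delta+2\rho)f\leq C\vp$. Hence (a)--(c) hold strictly for $\vp'=f+c\Psi$ when $T$ is large. So does (d), because $|E|+|\nabla E|\leq Cx\leq Ce^{-T}\Psi$.

On $\{T\leq s\leq T+1\}$ we have $\vp'=c\Psi$, and $g'-g$ is $O(e^{-T})$ with each of its derivatives. So (a)--(c) hold strictly for large $T$. For (d), take normal coordinates on $Z$ at any point, and dilate these, $x$ and $y$ by $e^T$. In the dilated coordinates $e^{2T}x^2g'$ converges smoothly to the Euclidean metric on bounded parts of this region, up to the boundary and uniformly in the chosen point. Comparing with hyperbolic space by means of \eqref{conf}, we get
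\[
 |E(g')|+|\nabla E(g')|=o(1)\,e^Tx=o(1)\,e^{-r},
\]
which gives (d) for large $T$.

On $\{s\geq T+1\}$ we have $(g',\vp')=(G,c\Psi)$, and Lemma \ref{slow} applies when $R$ and then $T$ are large.
\end{proof}

The next two lemmas are needed only for the statements on conformally compact metrics.

\begin{lemma}\label{positive}
In Lemma \ref{handle}, suppose that $N=D^k$ with $k\leq n-3$, and that the conformal infinity of $g$ contains a metric of positive scalar curvature. Then so does that of $g'$, if $R$ and then $T$ are large enough.
\end{lemma}

\begin{proof}
The case $k=0$ is clear, so let $k\geq1$. For a metric $\gamma$ in dimension $n-1$ put
\[
 \mathcal Y_\gamma(u)=\int|\nabla u|^2+\tfrac{n-3}{4(n-2)}\scal_\gamma u^2 .
\]
On a closed manifold, $[\gamma]$ contains a metric of positive scalar curvature if and only if $\mathcal Y_\gamma$ is positive definite.

Let $f$ be a smooth positive function on $\partial X\setminus Z$ equal to $|y|$ near $Z$, and let $\hat\gamma=f^{-2}\gamma_0$. The codimension $\ell+1$ of $Z$ is at least $3$. So Hardy's inequality and the hypothesis give $\int f^{-2}u^2\leq C\,\mathcal Y_{\gamma_0}(u)$. By conformal covariance, $\mathcal Y_{\hat\gamma}(u)\geq C^{-1}\int u^2$ for $u$ compactly supported in $(\partial X\setminus Z,\hat\gamma)$.

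The conformal infinity of $g'$ has a representative $\gamma'$ which equals $f^{-2}x^2g'|_{T\partial X}$ outside $\{s>2T\}$, and equals
\[
 g_{S^\ell}+(B_\kappa/A_\kappa)^2g_N
\]
on $\{s\geq T+1\}$. Outside $\{s>2T\}$ it is $O(e^{-T})$-close to $\hat\gamma$ in $C^2$. Since $\scal_{\hat\gamma}$ is bounded, there is $c_1>0$, independent of large $T$, with $\mathcal Y_{\gamma'}(u)\geq c_1\int u^2$ for $u$ supported in that region.

On $\{s\geq T+1\}$ let $t=\xi'A_\kappa/B_\kappa$, extended by zero on the cap. By \eqref{sec} and \eqref{rel}, on each model
\[
 a^{-2}-\kappa b^{-2}-(\alpha-\beta)^2=(K_{aa}+1)+p+2q\geq0 .
\]
So $\kappa a^2\leq b^2$, and hence $t\leq\coth R$. Let $V$ be the vector field of length $\unm(k-1)t$ in the direction of $\partial_s$. As $T\to\infty$,
\[
 \scal_{\gamma'}=\ell(\ell-1)-k(k-1)t^2+o(1),\quad \divg V-|V|^2=\tfrac14(k-1)^2t^2+o(1).
\]
Expanding $\int|\nabla u+uV|^2\geq0$, we find for $u$ supported in this region that $\mathcal Y_{\gamma'}(u)\geq\int(F(t^2)-o(1))u^2$, where
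\[
 F(t^2)=\tfrac14(k-1)^2t^2+\tfrac{n-3}{4(n-2)}\left(\ell(\ell-1)-k(k-1)t^2\right).
\]
The function $F$ is affine, with $F(0)>0$ and $F(1)=\frac14(\ell-1)^2>0$. So it is positive on $[0,\coth^2R]$ for large $R$. After decreasing $c_1$, the bound $\mathcal Y_{\gamma'}(u)\geq c_1\int u^2$ holds in this region too.

The two regions overlap in $\{T+1\leq s\leq2T\}$. Take $\chi_1,\chi_2$ supported in them, with $\chi_1^2+\chi_2^2=1$ and $|\nabla\chi_i|=O(1/T)$. Then
\[
 \mathcal Y_{\gamma'}(u)=\sum_i\Big(\mathcal Y_{\gamma'}(\chi_iu)-\int|\nabla\chi_i|^2u^2\Big)\geq\left(c_1-O(T^{-2})\right)\int u^2
\]
for all $u$, as required.
\end{proof}

\begin{lemma}\label{regular}
If $(g,\vp)$ is a good pair on $X$, then the Einstein metric $g+h$ of Lemma \ref{perturb} is conformally compact and has the same conformal infinity as $g$.
\end{lemma}

\begin{proof}
Here $\mathcal X^j=C^{j,1/2}_\delta$, and we showed that $P$ is invertible for this weight. By Theorem \ref{lee} it is invertible for every weight in $(0,n-1)$. Hence $u\in C^{2,1/2}_\delta$ and $Pu\in C^{0,1/2}_\mu$, with $\delta\leq\mu<n-1$, imply $u\in C^{2,1/2}_\mu$.

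We first solve the equation formally, as in \cite[\S2]{GL}. If $x^2h_0$ is smooth on $X$, small, and zero on $\partial X$, then $x^2\Phi(h_0)$ is smooth and zero on $\partial X$. Changing $x^2h_0$ at order $x^j$ changes $x^2\Phi(h_0)$ at that order through the indicial map of $\unm P$ at $j$. This map is invertible for $j=1,2$, because $n-1\geq3$. So there is such an $h_0$, supported near $\partial X$, with $\Phi(h_0)\in C^{0,1/2}_3$.

The difference $u=h-h_0$ satisfies
\[
 \unm Pu=-\Phi(h_0)-\left(\mathcal Q(h)-\mathcal Q(h_0)\right).
\]
Both $h$ and $h_0$ lie in $C^{2,1/2}_\delta$. So if $u$ has weight $\mu$, the right-hand side has weight $\min\{3,\mu+\delta\}$. After finitely many steps we get $u\in C^{2,1/2}_{5/2}$. The coordinate derivatives of $x^2u$ of order $j\leq2$ are then $O(x^{5/2-j})$. Therefore $x^2(g+h)=x^2g+x^2h_0+x^2u$ is of class $C^2$ on $X$, and it equals $x^2g$ on $\partial X$.
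\end{proof}

\begin{proof}[Proof of Theorem \ref{maincc}]
Starting from the empty manifold, apply Lemma \ref{handle} to each handle in turn. This gives a good pair on $X$, and Lemmas \ref{perturb} and \ref{regular} give the metric. The last assertion follows from Lemma \ref{positive}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i) If there are finitely many critical points, then $M$ is the interior of a compact handlebody and the previous proof applies. Otherwise, after separating the critical values, $M$ is the increasing union of compact sublevel sets $M_j$, each obtained from the previous one by adding a collar and one handle of index at most $n-2$.

We construct inductively compact manifolds $X_j$ with good pairs $(g_j,\vp_j)$, subsets $K_j\subset X_j$ which are complements of open collars, and diffeomorphisms $M_j\to K_j$. Given these data, transfer the next attaching map to $\partial K_j$, and from there along the collar to $\partial X_j$. Apply Lemma \ref{handle} without changing the pair near $K_j$, to obtain $X_{j+1}$ and $(g_{j+1},\vp_{j+1})$. Let $K_{j+1}$ be the complement of a collar of $\partial X_{j+1}$, so thin that $K_{j+1}$ contains the $1$-neighbourhood of $K_j$. The region between $\partial K_j$ and $\partial K_{j+1}$ is a collar with the given handle attached, so the diffeomorphism extends to $M_{j+1}\to K_{j+1}$.

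The pairs stabilize on each $K_j$, and so define a $(\Lambda,\ve)$-pair on $\bigcup_jK_j\cong M$. Its metric is complete, since a divergent curve crosses infinitely many shells of width at least one. Lemma \ref{perturb} gives the Einstein metric, and the curvature bound follows from (a) and the estimate on $h$.

(ii) We repeat the construction in dimension $n+m$, with $\Or(m+1)$ acting on the second factor of $M\times S^m$. A handle of index $i$ in $M$ corresponds in Lemma \ref{handle} to $N=D^i\times S^m$, whose dimension is at most $n+m-2$. Choose $\gamma_0$ and $\gamma_N$ invariant, and take the tubular neighbourhoods from the base. Then $x,s,r,\kappa$, and hence all the pairs, are invariant. By Lemma \ref{perturb} so is the Einstein metric.

The isotropy group $\Or(m)$ acts trivially on $TM$, and irreducibly and without fixed vectors on $TS^m$. So an invariant metric has the form $g+w^2g_{S^m}$. The base is complete because the total space is. If $w$ were constant, the Ricci curvature along $S^m$ would be non-negative, which is not the case.
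\end{proof}

\begin{proof}[Proof of Corollary \ref{coromain}]
(i) The pair $(X,\partial X)$ is $1$-connected and $n\geq5$. By handle trading \cite{Wll}, $X$ is obtained from a collar of its boundary by attaching handles of index at least $2$. The dual decomposition has indices at most $n-2$, so Theorem \ref{maincc} applies. For the second statement, take $X$ to be the complement of an open ball.

(ii) A connected orientable filling of dimension at least $5$ can be made simply connected by surgery on circles in its interior, and then (i) applies. A closed connected orientable $3$-manifold bounds a $4$-ball with $2$-handles attached \cite{Lic}, and then Theorem \ref{maincc} applies.

(iii) Let $\pi$ be the projection and $f\geq0$ a proper Morse function on the base. Then $v\mapsto f(\pi(v))+|v|^2$ is a proper Morse function with the same indices as $f$, and Theorem \ref{main} applies.

(iv) The good pair on $N\times D^2$ given by Lemma \ref{handle} with $X=\emptyset$ is $\Or(2)$-invariant, so the claim follows from Lemmas \ref{perturb} and \ref{regular}. As above, the Einstein metric has the static form $g+w^2d\theta^2$, with $w$ vanishing exactly on $N\times\{0\}$.
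\end{proof}

\end{document}
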